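\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\partial}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Map}{\operatorname{Map}}
\def\m{\medskip}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{cory}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{constructions}[subsection]{Constructions}
\theoremstyle{remark}
\newtheorem{question}[subsection]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Fillings as retracts]
{Symplectic fillings as retracts of closed symplectically aspherical manifolds}
\author{Claude}
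\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every symplectically aspherical manifold with convex boundary is a retract of a closed symplectically aspherical manifold of the same dimension. In particular, every closed connected manifold is a Lagrangian retract of such a manifold. The proofs use Lefschetz fibrations equipped with a map to a fixed space.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A symplectic manifold $(M,\om)$ is {\em symplectically aspherical} if $\om$ integrates to zero over every map $S^2\to M$. Following a question of Gompf \cite{G}, the papers \cite{IKRT,KRT} study the fundamental groups of closed manifolds of this kind. K\c edra, Rudyak and Tralle \cite{KRT} determined the abelian ones. They did so by constructing Lefschetz fibrations whose fundamental group is the product of a prescribed group and a surface group.

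Here we prescribe a whole piece of the symplectic manifold. By a {\em filling} we mean a compact connected symplectic manifold with non-empty convex boundary. Liouville domains, and in particular Weinstein domains and disc cotangent bundles, are symplectically aspherical fillings.

\begin{question}\label{q:main}
Which fillings occur as $\pi_1$-injective domains in closed symplectically aspherical manifolds?
\end{question}

Such embeddings allow one to transfer Floer theory from the domain to the closed manifold, see e.g. \cite{Ma}. The filling must of course be symplectically aspherical. We show that there is no other restriction, and that all of its homotopy and homology can be made to survive.

\begin{theorem}\label{T:main}
A filling embeds in a closed symplectically aspherical manifold of the same dimension, as a retract, if and only if it is symplectically aspherical.
\end{theorem}

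A compact smooth manifold is a retract of its double, but a symplectic form cannot be doubled. Theorem~\ref{T:main} comes from a substitute for the double which exists for every filling. Let $\Si=\Si_{g_1}\times\dots\times\Si_{g_n}$ be a product of closed oriented surfaces with all $g_i\ge2$. An {\em area class} on $\Si$ is a real linear combination of the orientation classes of the factors.

\begin{theorem}\label{T:double}
Every filling $(V,\om)$ of dimension $2n$ is a domain in a closed connected symplectic manifold $(M,\Om)$ which has a retraction $r:M\to V$ and a map $t:M\to\Si$, constant on $V$, such that
$$
[\Om]=r^*[\om]+t^*b .
$$
Here $\Si$ is a product of $n$ surfaces as above and $b$ is an area class.
\end{theorem}

For Weinstein domains we also compute the fundamental group, in the spirit of \cite{KRT}.

\begin{theorem}\label{T:group}
If $V$ is a Weinstein domain and $n\ge2$, then $M$ can be chosen so that $(r,t)$ induces an isomorphism
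$$
\pi_1(M)\cong\pi_1(V)\times\pi_{g_1}\times\dots\times\pi_{g_n}.
$$
\end{theorem}

It follows that every closed connected manifold is a Lagrangian retract of a closed symplectically hyperbolic manifold, and that every contact manifold has a symplectically aspherical cap (Corollaries \ref{c:lagr} and \ref{c:contact}).

\m
Embeddings of fillings in closed symplectic manifolds are well known. Lisca and Mati\'c \cite{LM} embedded Stein domains in projective manifolds. Caps for contact $3$-manifolds were constructed by Etnyre and Honda \cite{EH}, see also \cite{AO,E2}. In higher dimensions they are due to Conway and Etnyre \cite{CoE} and to Lazarev \cite{L}, who reduce the problem to the Stein case. These results do not provide a retraction, and in general a projective embedding cannot have one.

\begin{example}\label{E:kahler}
Let $V$ be the disc cotangent bundle of the Heisenberg nilmanifold. It has a Massey product $\langle x,x,y\rangle$ that does not contain zero. If $r:M\to V$ is a retraction, then $\langle r^*x,r^*x,r^*y\rangle$ does not contain zero either, as one sees by restricting to $V$. Hence $V$ is not a retract of any closed K\"ahler manifold \cite{DGMS}.
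\end{example}

\m
For Weinstein domains we argue by induction on the dimension. We present the domain as a Lefschetz fibration over a disc \cite{GP}, close the fiber by the inductive hypothesis, and close the base by writing the monodromy as a product of commutators. The last step is familiar in dimension four, cf. \cite{E2}. We carry it out in a group that remembers the retraction. The lantern relation is replaced by a relation which we extract from the theorems of Lazarev \cite{L} and of Breen, Honda and Huang \cite{BHH}. A general filling is reduced to a Weinstein domain by the stacking argument of \cite{CoE,L}, applied to the filling turned upside down. The method gives no bound on the genera $g_i$, and it does not make $M$ aspherical in the usual sense.

\m
We write $\pi_g=\pi_1(\Si_g)$. Cohomology has real coefficients unless stated otherwise. Contact structures are cooriented, and Weinstein domains are connected.

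\section{Weinstein Lefschetz fibrations}\label{S:wlf}

Lagrangian spheres are always parametrized, so that a sphere $S$ has a well-defined Dehn twist $\tau_S$.

\begin{df}
Let $S$ be an exact Lagrangian sphere in a Weinstein domain $P$ of dimension $2d$. It is {\em regular} \cite{EGL} if, after a Weinstein homotopy, a disc cotangent bundle of $S$ is a Weinstein subdomain of $P$. A {\em dual disc} for a Lagrangian sphere is a Lagrangian disc with Legendrian boundary in $\p P$ that meets the sphere transversally in exactly one point.
\end{df}

A generic Legendrian sphere misses the isotropic attaching spheres of any given Weinstein handles. Therefore a dual disc extends, by the Liouville flow, when handles are attached. Applying this to a cotangent fiber, we see that a regular sphere has a dual disc.

\begin{constructions}[{\cite[\S16]{S}, \cite[\S6]{GP}}]\label{constr}
(a) Let $S_1,\dots,S_k$ be Lagrangian spheres in a symplectic manifold $F$ of dimension $2d$. There is a {\em model Lefschetz fibration} over a disc with fiber $F$ and vanishing cycles $S_i$. It carries a closed $2$-form which is the given symplectic form on the regular fibers. Near each critical point this form is K\"ahler and the projection is holomorphic. The fibration is a product away from a neighborhood of $\bigcup S_i$. Its total space deformation retracts to the union of $F$ and the thimbles, which are $(d+1)$-cells attached along the $S_i$.

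\m
(b) Suppose that the fiber is a Weinstein domain $P$ and the spheres are exact. Then the form in (a) has a primitive which is the Liouville form of $P$ on the product part. Add a large multiple of an area form of the disc and round the corners. The result is a Liouville domain, deformation equivalent to the Weinstein domain $X=|P;S_1,\dots,S_k|$ obtained from $P\times D^2$ by attaching $k$ critical handles. We have
\begin{equation}\label{eq:chi}
\chi(X)=\chi(P)+(-1)^{d+1}k .
\end{equation}
The contact manifold $\p X$ is supported by the open book with page $P$ and monodromy $\tau_{S_1}\cdots\tau_{S_k}$.

\m
(c) A {\em positive stabilization} of an open book attaches a critical handle to the page along the boundary of a Lagrangian disc. It multiplies the monodromy by the twist along the union of this disc and the core of the handle. The cocore is a dual disc for the new sphere.
\end{constructions}

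\begin{theorem}\label{T:gp}
Every Weinstein domain of dimension at least four is deformation equivalent to some $|P;S_1,\dots,S_k|$ with all $S_i$ regular.
\end{theorem}

\begin{proof}
Apart from regularity, this is \cite[Theorem 1.10]{GP}. The fibration there comes from a holomorphic function $\pi$ on a Stein domain. The domain $P$ is a regular fiber, its Weinstein structure is given by a strictly plurisubharmonic function $\phi$ on the total space, and the $S_i$ are the vanishing cycles. We may change $\phi$ away from the boundary and move the fiber along a vanishing path. Both operations give a Weinstein homotopy of $P$ that carries the vanishing cycle along.

Choose coordinates at a critical point $p$ with $\pi=\pi(p)+\sum z_j^2$, and a cut-off function $\beta$ equal to $1$ near $p$. For small $\varepsilon>0$ the function $\phi+\varepsilon\beta\log|z|$ is strictly plurisubharmonic away from $p$. In the coordinate ball take its regularized maximum with $|z|^2-c$, where $c$ is large. The new function is strictly plurisubharmonic, equals $\phi$ outside the ball, and equals $|z|^2-c$ near $p$. Fix a small $\delta>0$. In a fiber close to the singular one, the set $\{|z|\le\delta\}$ is then a component of a sublevel set. It is a disc cotangent bundle of the vanishing cycle, which is therefore regular.
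\end{proof}

The Giroux correspondence of \cite{BHH} says that two strongly Weinstein open books supporting the same contact manifold have a common positive stabilization. A twist along a regular sphere preserves the Weinstein homotopy class of the page, so the open books arising in Theorem~\ref{T:gp} are strongly Weinstein. We use the following special case.

\begin{theorem}[\cite{BHH}]\label{T:bhh}
Let $|P;S_1,\dots,S_k|$ and $|P';S'_1,\dots,S'_{k'}|$ have regular vanishing cycles and contactomorphic boundaries. After finitely many positive stabilizations, the completed pages of their open books are isomorphic, and the monodromies are conjugate up to compactly supported symplectic isotopy.
\end{theorem}

\begin{prop}\label{P:relation}
For every $d\ge1$ there are a Weinstein domain $Q$ of dimension $2d$ and Lagrangian spheres $A_1,\dots,A_l,A'_1,\dots,A'_{l'}$ in $Q$, each with a dual disc, such that $l\ne l'$ and
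$$
\tau_{A_1}\cdots\tau_{A_l}=\tau_{A'_1}\cdots\tau_{A'_{l'}}\quad\text{in }\pi_0\Symp_c(Q).
$$
\end{prop}

\begin{proof}
For $d=1$ take the lantern relation in the sphere with four holes. It has $l=4$ and $l'=3$, and each of the seven curves has a dual arc.

Let $d\ge2$. By \cite[Corollary 1.11]{L}, some contact structure on $S^{2d+1}$ has two Weinstein fillings $X$ and $X'$ that are not homotopy equivalent. A Weinstein filling of $S^{2d+1}$ is $d$-connected and has the homotopy type of a $(d+1)$-complex, so it is a wedge of $(d+1)$-spheres. Hence $\chi(X)\ne\chi(X')$.

Present $X$ and $X'$ as in Theorem~\ref{T:gp} and apply Theorem~\ref{T:bhh}. We obtain two factorizations of one mapping class of one completed page. All spheres in them have dual discs, since each of them is either one of the regular spheres or comes from a stabilization. A stabilization does not change the right-hand side of \eqref{eq:chi}, so the two factorizations have different lengths. Take for $Q$ a sufficiently large Weinstein domain in the completed page.
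\end{proof}

\section{Lefschetz fibrations with a map to a space}\label{S:maps}

Fix a closed connected symplectic manifold $(F,\om_F)$ of dimension $2d\ge2$, a connected CW complex $Z$ and a map $h:F\to Z$. The space
$$
\mathcal B=\Map(F,Z)\times_{\Symp(F)}E\Symp(F)
$$
classifies symplectic $F$-bundles together with a map from the total space to $Z$. Put $G=\pi_1(\mathcal B,h)$.

\begin{df}
A {\em marking} of a Lagrangian sphere $S\subset F$ is an extension $\nu$ of $h|_S$ to the ball $D^{d+1}$. By \ref{constr}(a), it determines an extension of $h$ to the model fibration with vanishing cycle $S$. The restriction to the boundary circle defines an element $\tau_{S,\nu}\in G$.
\end{df}

\begin{lemma}\label{L:conj}
{\rm(a)} Suppose that $h$ is constant on a domain $Q\subset F$. Then there is a homomorphism $\pi_0\Symp_c(Q)\to G$ that takes $\tau_S$ to $\tau_{S,\nu}$ for every Lagrangian sphere $S\subset Q$, where $\nu$ is the constant marking.

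{\rm(b)} If two marked spheres $(S,\nu)$ and $(S',\nu')$ meet transversally in exactly one point, then $\tau_{S,\nu}$ and $\tau_{S',\nu'}$ are conjugate in $G$.
\end{lemma}

\begin{proof}
(a) The group $\Symp_c(Q)$ fixes $h$, which gives a map $B\Symp_c(Q)\to\mathcal B$. The model fibration of $S$ is a product over $F\setminus Q$. The extension of $h$ given by the constant marking can be taken to be $h$ on this product and constant on the rest. This proves the claim about $\tau_S$.

(b) The markings extend $h$ to the union of $F$ with two balls attached along $S$ and $S'$. The two balls meet in a point, so their union is contractible. Hence the extended map is homotopic to one that is constant on both balls and on a neighborhood $Q$ of $S\cup S'$. Let $h'$ be its restriction to $F$. The homotopy identifies $G$ with $\pi_1(\mathcal B,h')$, and our two elements with the twists for the constant markings. The braid relation
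$$
\tau_S\tau_{S'}\tau_S=\tau_{S'}\tau_S\tau_{S'}
$$
holds in $\pi_0\Symp_c(Q)$, see \cite[\S16]{S}. This is true for any parametrizations, because they can be isotoped to be the standard ones of the plumbing near the intersection point. So $\tau_S$ and $\tau_{S'}$ are conjugate, and we apply (a).
\end{proof}

\begin{prop}\label{P:close}
Let $(S_i,\nu_i)$, $1\le i\le m$, be marked spheres such that the product of the $\tau_{S_i,\nu_i}$ lies in $[G,G]$. Then their model fibration, together with its map to $Z$, extends to a Lefschetz fibration $\pi:M\to\Si_g$ with $g\ge2$ and a map $H:M\to Z$. Outside the original disc, $\pi$ is a symplectic fiber bundle.

Suppose in addition that $h_*:\pi_1(F)\to\pi_1(Z)$ is an isomorphism, or that $d=1$ and $h_*$ is surjective with kernel normally generated by the $S_i$. Then $(H,\pi)$ induces an isomorphism $\pi_1(M)\cong\pi_1(Z)\times\pi_g$.
\end{prop}

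\begin{proof}
The boundary of the model fibration is classified by a null-homologous loop in $\mathcal B$. This loop bounds a map of a compact oriented surface, whose genus may be increased at will. Glue the bundle classified by this map to the model fibration.

The sequence $\pi_1(F)\to\pi_1(M)\to\pi_g\to1$ is exact, cf. \cite[\S8.1]{GS}, and the $S_i$ are null-homotopic in $M$. Under the additional hypothesis, $H_*$ therefore maps the image of $\pi_1(F)$ isomorphically onto $\pi_1(Z)$. The second claim follows.
\end{proof}

The next lemma is a relative form of the argument of Thurston and Gompf \cite[\S10.2]{GS}.

\begin{lemma}\label{L:form}
Let $\pi:M\to\Si_g$ be as above. Let $D\subset\Si_g$ be a disc over which $\pi$ is the model fibration of $S_1,\dots,S_k$, and let $\Om_D$ be its closed $2$-form. If $d=1$, assume that $S_{k+1},\dots,S_m$ are non-separating. Let $u\in H^2(M)$ restrict to $[\Om_D]$ over $D$, and let $\sigma$ be an area form on $\Si_g$.

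Then for all large $K$ the class $u+K\pi^*[\sigma]$ contains a symplectic form that equals $\Om_D+K\pi^*\sigma$ over $D$.
\end{lemma}

\begin{proof}
Cover $\Si_g$ by open discs $U_\alpha$, where $U_0$ is slightly larger than $D$. Choose the other discs disjoint from $D$ and with at most one critical value each, and let each critical value lie in the closure of only one disc. Over $U_\alpha$ we have a closed form $\Om_\alpha$ which is the given form on the fibers: the model form if there are critical values, and $\om_F$ in a trivialization otherwise.

We claim that $[\Om_\alpha]$ is the restriction of $u$. For $\alpha=0$ this is the hypothesis. For $\alpha\ne0$ the two classes agree on a regular fiber. Up to homotopy, $\pi^{-1}(U_\alpha)$ is $F$ with at most one $(d+1)$-cell, attached along a non-separating curve if $d=1$. So restriction to the fiber is injective on $H^2$.

Choose a form $\eta$ representing $u$, and write $\Om_\alpha=\eta+d\beta_\alpha$. For a partition of unity $\rho_\alpha$ subordinate to the cover, consider
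$$
\eta+d\Big(\sum(\rho_\alpha\circ\pi)\beta_\alpha\Big)+K\pi^*\sigma .
$$
This form has the required class and the required restriction over $D$. It is K\"ahler near the critical points for every $K\ge0$. Elsewhere it is symplectic on the fibers, hence non-degenerate for large $K$.
\end{proof}

\section{Weinstein domains as retracts}\label{S:weinstein}

The following statement contains Theorem~\ref{T:group}.

\begin{theorem}\label{T:weinstein}
Every Weinstein domain $(W,\lambda)$ of dimension $2n$ is a domain in a closed connected symplectic manifold $(M,\Om)$ with a retraction $r:M\to W$ and a map $t:M\to\Si=\Si_{g_1}\times\dots\times\Si_{g_n}$ such that:
\begin{enumerate}
\item[(i)] $t$ is constant on $W$, and $[\Om]=t^*b$ for an area class $b$;
\item[(ii)] $(r,t)_*:\pi_1(M)\to\pi_1(W)\times\pi_1(\Si)$ is surjective, and bijective if $n\ge2$.
\end{enumerate}
\end{theorem}

Because of the retraction, the map $H^2(M,W)\to H^2(M)$ is injective. So (i) implies the equality of relative classes
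\begin{equation}\label{eq:rel}
[\Om,\lambda]=t^*b\quad\text{in }H^2(M,W).
\end{equation}

\begin{proof}
Let $n=1$. Take for $M$ the connected sum of the double of $W$ with $\Si_2$, formed away from $W$, and extend the area form. Let $r$ collapse $\Si_2$ and fold the double, and let $t:M\to\Si_2$ collapse the double.

Now let $n\ge2$, put $d=n-1$, and assume the theorem in dimension $2d$. Write $W$, up to deformation, as $|P;S_1,\dots,S_k|$ with regular $S_i$. Let $E$ be the corresponding model fibration with fiber $P$. Deformation equivalent Liouville domains have isomorphic completions. Hence, for each sufficiently large area form on the disc, a rescaled copy of $W$ embeds symplectically in $E$ by a homotopy equivalence, whose homotopy class does not depend on the area form. Fix a homotopy inverse $e:E\to W$.

\m
{\em Step 1: enlarging the fiber.} Form the boundary connected sum of $P$, the domain $Q$ of Proposition~\ref{P:relation}, and the disc cotangent bundle of a sphere $R=S^d$. Extend $e|_P$ to a map $f$ from this sum to $W$ that is constant on the last two summands.

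Let $S$ be one of the spheres $S_i$, $A_j$, $A'_j$. Take a dual disc for $S$ in its own summand, and a cotangent fiber of $R$. We choose the boundaries of all these discs, for all $S$, to be pairwise disjoint. Attach a $1$-handle that joins the two discs into one Lagrangian disc $\Delta_S$, and then a critical handle along $\p\Delta_S$. The union $C_S$ of $\Delta_S$ and the core is a Lagrangian sphere. It meets each of $S$ and $R$ transversally in exactly one point. Extend $f$ over the $1$-handle arbitrarily, and over the critical handle so that the core is mapped in the same way as $\Delta_S$. Then $f|_{C_S}$ is null-homotopic.

Call the resulting Weinstein domain $P^+$. The homomorphism $f_*:\pi_1(P^+)\to\pi_1(W)$ is surjective, since its restriction to $\pi_1(P)$ is. If $n\ge3$, its kernel is normally generated by finitely many isotropic circles in $\p P^+$. We attach Weinstein $2$-handles along them and extend $f$. Thus we may assume that $f_*$ is bijective when $n\ge3$.

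\m
{\em Step 2: closing the fiber.} The inductive hypothesis gives a closed manifold $(F,\om_F)\supset P^+$, a retraction $r_F$, a map $t_F:F\to\Si'$ to a product of $n-1$ surfaces, and an area class $b'$. We apply Section~\ref{S:maps} to
$$
h=(f\circ r_F,\,t_F):F\longrightarrow Z=W\times\Si'.
$$
The homomorphism $h_*$ is surjective, and it is bijective if $n\ge3$.

Mark $S_i$ by the restriction of $e$ to its thimble, together with the constant map to $\Si'$. Give $A_j$, $A'_j$ and $R$ the constant markings, and mark the spheres $C_S$ arbitrarily. By Lemma~\ref{L:conj}(b), the twists along all these marked spheres have the same image $\tau$ in $G/[G,G]$. By Lemma~\ref{L:conj}(a) and Proposition~\ref{P:relation},
\begin{equation}\label{eq:torsion}
(l-l')\,\tau=0,\qquad l-l'\ne0 .
\end{equation}
For surfaces and without the map $h$, this is Harer's use of the lantern relation \cite{H}.

\m
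{\em Step 3: additional curves for $n=2$.} Let $n=2$, and let $C$ be one of the curves $C_S$. A neighborhood of $R\cup C$ is a punctured torus, so $F=F_0\#T^2$, and $h_*$ factors through $\pi_1(F_0)$. The group $\pi_1(Z)$ is finitely presented. Hence the kernel of $\pi_1(F_0)\to\pi_1(Z)$ is normally generated by finitely many elements $\gamma$.

Regard the torus summand as a handle with belt circle $R$, and slide one of its feet once around $\gamma$. This diffeomorphism fixes $R$. It takes $C$ to a simple curve $C_\gamma$ that meets $R$ once and represents $\gamma^{\pm1}$ in $\pi_1(F_0)$, up to conjugacy. So the non-separating curves $R$, $C$ and $C_\gamma$ normally generate the kernel of $h_*$. Mark the $C_\gamma$ arbitrarily. By Lemma~\ref{L:conj}(b), their twists also have image $\tau$.

\m
{\em Step 4: closing the base.} Start with the list $S_1,\dots,S_k$. If $n=2$, add $C$ and all the $C_\gamma$. Then add one or more copies of $R$, so that the length of the list is divisible by $l-l'$. By \eqref{eq:torsion}, the product of the corresponding twists lies in $[G,G]$. Proposition~\ref{P:close} gives
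$$
\pi:M\to\Si_g,\qquad H=(H_1,H_2):M\to W\times\Si',
$$
and $(H,\pi)$ induces an isomorphism of fundamental groups.

Over a disc $D$ containing the first $k$ critical values we have
$$
\pi^{-1}(D)=E\cup\big((F\setminus P)\times D\big).
$$
By the choice of the markings, we may take $H_1=e$ on $E$. We may also take $H_2$ to be constant on $E$ and equal to $t_F$ on the product part. The form $\Om_D$ and its primitive on $E$ define a class in
$$
H^2(\pi^{-1}(D),E)\cong H^2(F,P).
$$
This is the class of $\om_F$ and the Liouville form of $P$. It equals $t_F^*b'$, by \eqref{eq:rel} for the pair $(F,P^+)$. Hence $u=H_2^*b'$ restricts to $[\Om_D]$.

Lemma~\ref{L:form} now gives a symplectic form $\Om$ in the class $H_2^*b'+K\pi^*[\sigma]$, such that $E\subset M$ contains a rescaled copy of $W$. Multiply $\Om$ by a constant so that this copy is $W$ itself. The map $H_1|_W$ is homotopic to the identity, so $H_1$ is homotopic to a retraction $r$. The map $\pi$ is homotopic to a map $\pi'$ that is constant on $\pi^{-1}(D)$. Then $r$ and $t=(H_2,\pi')$ satisfy (i) and (ii).
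\end{proof}

\section{Symplectically aspherical caps}\label{S:caps}

We use four known results on manifolds of dimensions $2n-1$ and $2n$, where $n\ge2$.

\begin{enumerate}
\item[(A)] Let a connected cobordism have handles of index at most $n$, and an almost complex structure that extends the one given by a contact structure on its negative end. If $n=2$, assume that this contact structure is overtwisted. Then the cobordism has a Weinstein structure in the same homotopy class, with the given negative end \cite[Theorems 13.1 and 13.2]{CE}. For $n\ge3$ the negative end may be empty.
\item[(B)] Overtwisted contact structures on a closed connected manifold that are homotopic as almost contact structures are isotopic \cite{E1,BEM}.
\item[(C)] Contact $(+1)$-surgery on a loose (for $n=2$, stabilized) Legendrian sphere in the standard $S^{2n-1}$ gives an overtwisted manifold $Y_0$ \cite{CMP,DGS}. One critical handle undoes the surgery. So for every $Y$ there is a Weinstein cobordism from $Y\#Y_0$ to $Y$ which is a product outside a ball in $Y$.
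\item[(D)] Let $X_1$ and $X_2$ be Weinstein cobordisms with the same negative end $Y'$. Attaching the handles of both in general position gives a Weinstein cobordism $X\simeq X_1\cup_{Y'}X_2$. For $i=1,2$, it is Weinstein homotopic to $X_i$ followed by a Weinstein cobordism \cite[Theorem 1.1 and its proof]{L}, see also \cite{CoE}.
\end{enumerate}

A contact structure determines a stable complex structure. In the next three statements, $Y$ is a closed connected contact manifold of dimension $2n-1\ge3$, and $V$ is a compact connected stably complex manifold with boundary $Y$. No symplectic form on $V$ is needed.

\begin{lemma}\label{L:formal}
There are a Weinstein domain $N$ and a connected cobordism $U$ from $Y$ to $\p N$ with the following properties.
\begin{enumerate}
\item[(i)] $U$ has handles of index at most $n$.
\item[(ii)] $U$ has an almost complex structure extending those given by the contact structures on its two ends.
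\item[(iii)] The inclusion $Y\to V$ extends to a map $U\cup_{\p N}N\to V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a handle decomposition of $V$ without $2n$-handles, and let $N$ be the union of the handles of index less than $n$. Then $N$ has a Weinstein structure that induces the stable complex structure of $V$. For $n\ge3$ this follows from (A). For $n=2$ it is the standard structure on a $1$-handlebody.

Let $U$ be $V\setminus\operatorname{int}N$, turned upside down. It is a stably complex cobordism from $Y$ to $\p N$, and it satisfies (i) and (iii).

The pair $(SO/U,\,SO(2n)/U(n))$ of homogeneous spaces is $(2n-1)$-connected, and its homotopy group in degree $2n$ is $\Z$. So there is a single obstruction to (ii), namely an integer
$$
o(U)\in H^{2n}(U,\p U;\Z)=\Z .
$$
It is additive under composition of cobordisms. For a closed stably complex manifold $A$ the corresponding obstruction is $o(A)=\frac12(\chi(A)-c_n[A])$, cf. \cite{T}. In particular $o(S^{2n})=1$ for the trivial stable structure, and
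$$
o(U\#A)=o(U)+o(A)-1 .
$$

A connected sum with the stably framed $S^n\times S^n$ therefore changes $o(U)$ by $(-1)^n$. It remains to change $o(U)$ by $-(-1)^n$. If $n=2$, take the connected sum with $\C P^2$. If $n\ge3$, use (A) to give the punctured $S^n\times S^n$ a stably trivial Weinstein structure, and let $N'$ be its boundary connected sum with $N$. The cobordism from $\p N$ to $\p N'$ inside $N'$ is
$$
(\p N\times[0,1])\,\#\,(S^n\times S^n),
$$
and its obstruction is zero. So the product cobordism from $\p N$ to $\p N'$ has obstruction $-(-1)^n$. Append it to $U$ and replace $N$ by $N'$.

These operations preserve (i). They preserve (iii) because the new summands can be collapsed. Finitely many of them make $o(U)=0$.
\end{proof}

\begin{prop}\label{P:reduce}
There are a Weinstein domain $W$ and a Weinstein cobordism $C$ from $Y$ to $\p W$ such that the inclusion $Y\to V$ extends to a map $C\cup_{\p W}W\to V$.
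\end{prop}

\begin{proof}
Take $U$ and $N$ from Lemma~\ref{L:formal}. Sum $U$ with $Y_0\times[0,1]$ along an arc joining its two ends, using a unitary framing of the arc. This gives an almost complex cobordism from $Y\#Y_0$ to $\p N\#Y_0$. Its negative end is overtwisted, so by (A) it has a Weinstein structure. The contact structure induced on its positive end is homotopic to that of $\p N\#Y_0$.

Sum it with a second copy of $Y_0\times[0,1]$, along a Liouville trajectory joining the two ends. The negative end becomes $Y'=Y\#Y_0\#Y_0$. The positive end is now overtwisted, so by (B) it is isotopic to $\p N\#Y_0\#Y_0$. Applying (C) twice at the positive end, we obtain a Weinstein cobordism $X_2$ from $Y'$ to $\p N$. Applying (C) twice to $Y'$, we obtain a Weinstein cobordism $X_1$ from $Y'$ to $Y$.

Collapsing the summands $Y_0$ gives maps $X_1\to Y\subset V$ and $X_2\to U\to V$ that agree on $Y'$. Up to homotopy, they restrict to the given maps on the positive ends $Y$ and $\p N$. Together they define a map to $V$ on the cobordism $X$ of (D). Write $X$ as $X_1$ followed by $C$, and as $X_2$ followed by $C'$, and put $W=N\cup C'$. Then $C$ and $W$ have the same positive boundary, and the restrictions of $X\to V$ to $C$ and $C'$ give the required map.
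\end{proof}

A {\em cap} of $(Y,\alpha)$, where $\alpha$ is a contact form, is a compact symplectic manifold $(E,\Om)$ with concave boundary $Y$ and $\Om|_Y=d\alpha$.

\begin{theorem}\label{T:cap}
For every contact form $\alpha$ on $Y$ there are a connected cap $(E,\Om)$, a map $q:E\to V$ equal to the identity on $Y$, and a map $t:E\to\Si$ to a product of $n$ surfaces, constant on $Y$, such that
$$
[\Om,\alpha]=t^*b\quad\text{in }H^2(E,Y)
$$
for an area class $b$.
\end{theorem}

\begin{proof}
Take $W$ and $C$ from Proposition~\ref{P:reduce}, and let $M_W\supset W$ be given by Theorem~\ref{T:weinstein}. Put
$$
E=C\cup_{\p W}(M_W\setminus\operatorname{int}W).
$$
After rescaling the two pieces and inserting parts of symplectizations, the Liouville forms match along $\p W$ and restrict to $\alpha$ on $Y$.

On $C$ let $q$ be the map of Proposition~\ref{P:reduce}. On the second piece let $q$ be the retraction to $W$ followed by the map $W\to V$. Extend $t$ over $C$ as a constant. Since the Liouville form extends over $C$, the class $[\Om,\alpha]$ is the image of a multiple of the class \eqref{eq:rel} in $H^2(M_W,W)\cong H^2(E,C)$.
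\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:double}]
For $n=1$ use the first paragraph of the proof of Theorem~\ref{T:weinstein}. Let $n\ge2$. Attaching symplectic $1$-handles makes $\p V$ connected. The enlarged filling retracts to $V$ and has the same second cohomology. So we may assume that $Y=\p V$ is connected.

Let $\alpha$ be the contact form on $Y$, and take $(E,\Om_E)$, $q$, $t$ and $b$ from Theorem~\ref{T:cap}. For $T>1$ put
$$
M=V\cup([0,T]\times Y)\cup E,
$$
with the symplectic form $\Om_T$ equal to $\om$, $d(e^s\alpha)$ and $e^T\Om_E$ on the three pieces. The identity of $V$, the projection to $Y$ and the map $q$ define a retraction $r:M\to V$. Extend $t$ to $M$ as a constant.

Choose a function $\beta(s)$ that equals $e^s$ near $0$ and vanishes for $s\ge1$. Let $\kappa$ be the closed form equal to $\om$, $d(\beta\alpha)$ and $0$ on the three pieces. Then
$$
[\Om_T]=[\kappa]+e^T\,t^*b .
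$$
The class $r^*[\om]-[\kappa]$ vanishes on $V\cup([0,T]\times Y)$. Hence it is represented by a closed form $\eta$ supported in the interior of $E$, and $\eta$ can be chosen independently of $T$. For large $T$ the form $e^T\Om_E+\eta$ is non-degenerate. So $\Om=\Om_T+\eta$ is a symplectic form that restricts to $\om$ on $V$, and
$$
[\Om]=r^*[\om]+t^*(e^Tb).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
A domain in a symplectically aspherical manifold is symplectically aspherical. Conversely, let $[\om]$ vanish on $\pi_2(V)$, and take $M$ from Theorem~\ref{T:double}. Then $r^*[\om]$ vanishes on $\pi_2(M)$. So does $t^*b$, because $\pi_2(\Si)=0$.
\end{proof}

A closed symplectic manifold is {\em symplectically hyperbolic} if the lift of its form to the universal cover has a bounded primitive \cite{K}. This is stronger than symplectic asphericity.

\begin{cory}\label{c:hyp}
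Every connected Liouville domain is a retract of a closed symplectically hyperbolic manifold of the same dimension.
\end{cory}

\begin{proof}
Here $[\om]=0$, so $[\Om]=t^*b$, and we may take $t$ smooth. The area form of the hyperbolic plane has a bounded primitive. Having a bounded primitive on the universal cover is preserved by linear combinations, by pull-backs between closed manifolds, and by adding exact forms.
\end{proof}

\begin{cory}\label{c:lagr}
Every closed connected manifold $L$ of dimension $n\ge2$ is a Lagrangian submanifold and a retract of a closed symplectically hyperbolic manifold $(M,\Om)$ with
$$
\pi_1(M)\cong\pi_1(L)\times\pi_{g_1}\times\dots\times\pi_{g_n}.
$$
The form $\Om$ vanishes on $\pi_2(M,L)$.
\end{cory}

\begin{proof}
Apply Theorem~\ref{T:weinstein} to the disc cotangent bundle of $L$, and argue as in Corollary~\ref{c:hyp}. Since $\pi_1(L)\to\pi_1(M)$ is injective, the map $\pi_2(M)\to\pi_2(M,L)$ is surjective. This gives the last claim.
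\end{proof}

\begin{cory}\label{c:contact}
Every closed connected contact manifold $Y$ of dimension at least three has a symplectically aspherical cap. It is a separating hypersurface of contact type in a closed symplectically aspherical manifold if and only if it has a symplectically aspherical filling.
\end{cory}

\begin{proof}
The complex bordism groups vanish in odd dimensions, so Theorem~\ref{T:cap} applies to $Y$. The class of the resulting cap is pulled back from the aspherical space $\Si$. For the second claim, one side of a separating hypersurface of contact type is a filling, and the converse is Theorem~\ref{T:main}.
\end{proof}

\end{document}
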